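# Higher arithmetic intersection theory over arithmetic rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burgos Gil and Goswami constructed an intersection theory of higher cycles with Green currents for smooth projective varieties over a field. They asked whether it extends to arithmetic rings. We show that it does, with rational coefficients for the product, as in the theory of Gillet and Soulé. We prove a moving lemma for Bloch's cycle complex on regular schemes of any characteristic, and an integral localization theorem that needs no base field or semi-local base. We also remove Milnor's conjecture from their non-vanishing result.

## 1. Introduction

### 1.1. Previous work

Gillet and Soulé [GS2] constructed the arithmetic Chow ring $\widehat{\mathrm{CH}}^*(X)_{\mathbb Q}$ of a regular arithmetic variety over an arithmetic ring. Higher arithmetic Chow groups are due to Goncharov [Go] and Burgos Gil–Feliu [BF].

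Burgos Gil and Goswami [BG] defined larger groups $\widehat{\mathrm{CH}}^p(X,n)$ by higher cycles and Green currents. Their main theorem [BG, 7.12] gives an associative, graded commutative product when $X$ is smooth and projective over an arithmetic *field*. They state the case of arithmetic rings as open [BG, §1.1].

Over number rings there are related theories that are not defined by cycles. These include Arakelov motivic cohomology [HS], which corresponds to classes with zero curvature form, and the $K$-theoretic theories of Takeda [Ta] and Bunke–Tamme [BT].

The obstacle for cycles is algebraic.

- Over a field, Bloch's complex satisfies localization [Bl]. For smooth varieties it also satisfies a moving lemma and computes rational $K$-theory [L1].
- Levine [L2] proved localization over semi-local principal ideal domains. Over $\mathbb Z$, his theorem concerns Zariski hypercohomology, not the homology of the cycle complex itself.
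- For smooth schemes over Dedekind domains, Spitzweck [Sp] constructed products on the hypercohomology by homotopical methods.
- Xu [Xu] recently compared the cubical and simplicial complexes over semi-local principal ideal domains. He points out that improper intersections in special fibres obstruct the product of cycles.

### 1.2. Results

Let $A$ be an arithmetic ring [GS2, 3.1.1]: an excellent regular Noetherian domain with a finite, non-empty, conjugation-stable set of complex embeddings. Assume $\dim A<\infty$, and let $F$ be its fraction field.

An *arithmetic variety* is a regular, flat, quasi-projective $A$-scheme $X$ with $X_F$ projective. Any bad reduction is allowed.

Let $z^p(X)$ be Bloch's cubical complex (§2), and put $\mathrm{CH}^p(X,n)=H_n(z^p(X))$, with no sheafification. Let $\mathfrak D^*(X,p)\subset{}'\mathfrak D^*(X,p)$ be the Thom–Whitney Deligne complexes of forms and of currents attached to $X_F$ in [BG]. Restriction to $X_F$, followed by Goncharov's regulator, is a chain map
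$$\mathcal P:z^p(X)_*\to{}'\mathfrak D^{2p-*}(X,p).$$

We copy the definition of [BG]. An *arithmetic cycle* is a pair $(Z,g)$ with the following properties:

- $Z\in z^p(X)_n$ and $\partial Z=0$;
- $g\in{}'\mathfrak D^{2p-n-1}(X,p)/\operatorname{im}d$;
- $\omega(Z,g):=\mathcal P(Z)+dg$ is a smooth form.

The group $\widehat{\mathrm{CH}}^p(X,n)$ is the quotient by the pairs $(\partial T,-\mathcal P(T))$. Put $\zeta(Z,g)=[Z]$ and $\widehat{\mathrm{CH}}^p(X,n)^0=\ker\omega$.

**Theorem A.** *Let $X$ be an arithmetic variety over $A$.*

1. *We have $\mathrm{CH}^p(X,n)_{\mathbb Q}\cong K_n(X)^{(p)}_{\mathbb Q}$, and there is an exact sequence*
$$\mathrm{CH}^p(X,n+1)\to\mathfrak D^{2p-n-1}(X,p)/\operatorname{im}d\to\widehat{\mathrm{CH}}^p(X,n)\xrightarrow{\zeta}\mathrm{CH}^p(X,n)\to0.$$

2. *Any two classes in $\widehat{\mathrm{CH}}^p(X,n)_{\mathbb Q}$ and $\widehat{\mathrm{CH}}^q(X,m)_{\mathbb Q}$ have representatives meeting properly on all of $X$. For such representatives, the formula*
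$$(Z,g_Z)\cdot(W,g_W)=(Z\cdot W,\;g_Z*g_W)$$
*defines a product on $\bigoplus_{p,n}\widehat{\mathrm{CH}}^p(X,n)_{\mathbb Q}$. It is unital, associative, and graded commutative in $n$. The maps $\zeta$, $\omega$, and restriction to the Burgos Gil–Goswami ring of $X_F$ are multiplicative.*

3. *Every morphism $f:Y\to X$ of arithmetic varieties induces a homomorphism $f^*$ of these rings, functorially in $f$.*

4. *If $f$ is proper and $f_F$ is smooth of relative dimension $e$, there is a functorial map $f_*:\widehat{\mathrm{CH}}^p(Y,n)\to\widehat{\mathrm{CH}}^{p-e}(X,n)$. Rationally, $f_*(f^*\alpha\cdot\beta)=\alpha\cdot f_*\beta$.*

5. *Let $Y\subset X$ be closed with $Y_F=\emptyset$, and let $U=X\setminus Y$. Write $\mathrm{CH}_Y$ for the homology of the complex of chains supported over $Y$. With integer coefficients, there is an exact sequence*
$$\widehat{\mathrm{CH}}^p(U,n+1)^0\to\mathrm{CH}^p_Y(X,n)\to\widehat{\mathrm{CH}}^p(X,n)\to\widehat{\mathrm{CH}}^p(U,n)\to\mathrm{CH}^p_Y(X,n-1)\to\mathrm{CH}^p(X,n-1).$$

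For $A=F$ this is the product of [BG], tensored with $\mathbb Q$. We do not claim an integral product over rings. Already for $n=0$, [GS2] needs rational coefficients for general regular $X$.

Theorem A rests on two algebraic results which, to my knowledge, are new even over $\mathbb Z$.

Let $\mathcal C$ be a finite set of finite type morphisms $T\to X$, always understood to contain $\mathrm{id}_X$. A closed set $W\subset X\times\square^n$ is *$\mathcal C$-admissible* if its preimage in $T\times\Gamma$ has codimension at least $p$, for every $T\in\mathcal C$ and every face $\Gamma$. This means that the local ring of $T\times\Gamma$ has dimension at least $p$ at each point of the preimage. Chains with $\mathcal C$-admissible support form a subcomplex $z^p_{\mathcal C}(X)$.

**Theorem B (moving lemma).** *Let $X$ be an excellent regular Noetherian scheme of finite dimension with an ample line bundle. For every $\mathcal C$, the inclusion $z^p_{\mathcal C}(X)_{\mathbb Q}\to z^p(X)_{\mathbb Q}$ is a quasi-isomorphism. Both complexes have $n$-th homology $K_n(X)^{(p)}_{\mathbb Q}$.*

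**Theorem C (localization).** *Let $X$ be a Noetherian, universally catenary scheme with a dimension function. For every closed $Y\subset X$ and every $r$, the map*
$$z_r(X)/z_r(Y)\to z_r(X\setminus Y)$$
*is a quasi-isomorphism, with integer coefficients.*

Finally, for $\alpha\in\mathbb Q(i)\setminus\{0,1\}$, let $\langle\alpha\rangle\in\widehat{\mathrm{CH}}^1(\mathbb Q(i),1)$ be the point $\alpha\in\mathbb P^1\setminus\{1\}$ with zero Green current. In [BG, §8.2], the non-vanishing of some $\langle\alpha\rangle\cdot\langle1-\alpha\rangle$ is conditional on a conjecture of Milnor.

**Theorem D.** *Unconditionally, the products $\langle\alpha\rangle\cdot\langle1-\alpha\rangle$ span an infinite-dimensional $\mathbb Q$-subspace of $\widehat{\mathrm{CH}}^2(\mathbb Q(i),2)_{\mathbb Q}$.*

Theorems B and C share one method. We never choose a general point of a parameter space, since over $\mathbb Z$ there may be none. We make each move over a whole affine space of parameters, and remove the parameters at the end.

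## 2. Cycle complexes with parameters

Let $X$ be as in Theorem C. Schemes of finite type over $X$ inherit a dimension function, and dimensions refer to it. On a regular $X$ we use $-\operatorname{codim}$.

Put $\square=\mathbb A^1$, with faces $0$ and $1$. The coordinate $y=1/(1-t)$ identifies it with the model $\mathbb P^1\setminus\{1\}$ of [BG]. An *open face* $\Gamma^\circ$ is a face with its proper subfaces removed.

Let $Z_r(X,n)$ be the group of $(r+n)$-cycles on $X\times\square^n$ that are *admissible*: the support meets each $X\times\Gamma$ in dimension at most $r+\dim\Gamma$. It suffices to check open faces. These groups form a cubical abelian group, with face maps $\partial_i^\epsilon$ given by $y_i=\epsilon$. Its normalized complex is
$$z_r(X)_n=\bigcap_i\ker\partial_i^0,\qquad\partial=\sum_i(-1)^i\partial_i^1.$$
This is naturally a direct summand, isomorphic to the quotient by degenerate chains. For regular $X$ we have $z^p(X)=z_{-p}(X)$. We suppress the shift of $r$ on passing to $X\times\mathbb A^N$.

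We use two standard facts.

**(F1)** Let $\varphi$ be a polynomial map between affine spaces over $X$. If $\varphi^{-1}|V|$ has at most the expected dimension, the refined Gysin map gives a cycle $\varphi^*V$ supported on it. This operation is functorial. It agrees with flat pull-back and with proper intersection with a divisor. See [Fu, §§6.6, 20.1] and [St].

**(F2)** The maps $(y_j,y_{j+1})\mapsto y_jy_{j+1}$ give connections on our cubical groups, on their $\mathcal C$-admissible subgroups, and on the quotients used in §4. Hence each homology class has a representative all of whose faces vanish [BG, Prop. 2.5].

**Lemma 2.1 (specialization).** *Let $U\subset X$ be open, and take finitely many admissible chains over $X\times\mathbb A^1$ and $U\times\mathbb A^1$. There is an additive operation $\mathrm{sp}$, defined on these chains, their faces, and all chains $\mathrm{pr}^*Z$, with values in admissible chains over $X$ or $U$. It commutes with faces and with restriction to $U$, and $\mathrm{sp}\circ\mathrm{pr}^*=\mathrm{id}$. If the given chains are $\mathcal C$-admissible, we can arrange that their images are too.*

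Here $\mathcal C$ is base changed to $X\times\mathbb A^1$.

*Proof.* Let $c$ be the coordinate of $\mathbb A^1$. Consider the generic points of the intersections of the given supports with all faces. In the presence of $\mathcal C$, include the generic points of their preimages in each $T\times\mathbb A^1\times\Gamma$. These finitely many points determine prime ideals of $\mathbb Z[c]$.

Enlarge each prime to a maximal ideal. Every maximal ideal of $\mathbb Z[c]$ contains a monic polynomial, so some non-constant monic $g$ lies in all of them. Then $f_0=1+g$ and $f_1=1+cg$ vanish at none of our points.

For $f=f_0,f_1$, put
$$\mathrm{sp}_f(V)=\mathrm{pr}_*(\operatorname{div}(f)\cdot V).$$
Intersection with $\{f=0\}$ lowers the dimension on every face. The scheme $\{f=0\}$ is finite and flat over $X$. So $\mathrm{sp}_f(V)$ is admissible.

Similarly, cutting a preimage in $T\times\mathbb A^1\times\Gamma$ by $f$ raises its codimension to at least $p+1$. Its image in $T\times\Gamma$ then has codimension at least $p$.

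Proper intersections with divisors commute with one another and with finite push-forward. Thus $\mathrm{sp}_f$ commutes with faces. Finally, $\mathrm{sp}_f\circ\mathrm{pr}^*=\deg f$. Take $\mathrm{sp}=\mathrm{sp}_{f_1}-\mathrm{sp}_{f_0}$. ∎

Now let $X$ be regular. Let $S^p_{\mathcal C}(X)$ be the simplicial group of $\mathcal C$-admissible codimension $p$ cycles on $X\times\mathbb A^N\times\Delta^\bullet$, in the colimit over $N$ along pull-backs.

**Lemma 2.2.** *The complexes $z^p_{\mathcal C}(X)$ and $S^p_{\mathcal C}(X)$ are connected by quasi-isomorphisms, natural in $\mathcal C$.*

*Proof.* Let $P$ be a cube, a simplex, or $\mathbb A^1$ with no proper faces. Consider cubical or simplicial chains over $X\times\mathbb A^N\times P$ that are $\mathcal C$-admissible on all products of faces. Introduce a new parameter $a\in P$, with no face conditions, and substitute
$$x\longmapsto x+t(a-x)\qquad(x\in P).\tag{2.1}$$
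In the cubical case, $t$ is a new cube coordinate. In the simplicial case, $t$ runs through the simplicial maps $\Delta^n\to\Delta^1=\mathbb A^1$.

This substitution preserves $\mathcal C$-admissibility. Where $t\ne0$, the map is smooth because of the variable $a$. Where $t=0$, the new support lies in the pull-back of the old support by the projection.

So (2.1) gives a chain homotopy between $Z(x)$, viewed with an unused parameter $a$, and $Z(a)$, which is independent of $x$. If $Z$ is already independent of $x$, then $Z\mapsto Z(a)$ is just the transition map in $N$. Hence, in the colimit over $N$, pull-back along $P\to\mathrm{pt}$ is a quasi-isomorphism.

Following [L1, §4], form the double complex of chains on $X\times\mathbb A^N\times\square^m\times\Delta^n$, normalized in $m$, and let $N\to\infty$. By the previous paragraph, before normalization its homology in either direction is constant in the other. Both edges therefore include quasi-isomorphically into the total complex. The edges are $S^p_{\mathcal C}(X)$ and $\varinjlim_Nz^p_{\mathcal C}(X\times\mathbb A^N)$.

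It remains to show that $\mathrm{pr}^*:z^p_{\mathcal C}(X)\to z^p_{\mathcal C}(X\times\mathbb A^1)$ is a quasi-isomorphism. It is injective on homology by Lemma 2.1. If $Z$ is a cycle over $X\times\mathbb A^1$, then (2.1) gives $Z(x)-Z(a)=\partial T$. Specializing $a$ gives $Z-\mathrm{pr}^*\mathrm{sp}(Z)=\partial\,\mathrm{sp}(T)$, which proves surjectivity. ∎

## 3. The moving lemma

Let $X$ be as in Theorem B, and fix a globally generated ample line bundle $L$.

The idea of moving cycles through $K$-theory and homogeneous spaces is Levine's [L1]. Splitting exact sequences up to homotopy, and modelling $K$-theory by Grassmannians, follow Grayson–Walker [GW] and Morel–Voevodsky.

### 3.1. Input from $K$-theory

**(K1)** On smooth separated $X$-schemes of finite type, $K$ is an $\mathbb A^1$-invariant presheaf of connective spectra. There is a decomposition of presheaves of spectra $K_{\mathbb Q}=\bigoplus_qK^{(q)}$ into Adams eigenspaces [Ri; CD, §14.1]. The weight $p$ component of a vector bundle $E$ is $\mathrm{ch}_p(E)$, the usual polynomial in the Chern classes $c_i(E)\in K_0^{(i)}$.

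**(K2)** Let $Y$ be such a scheme and $W\subset Y$ closed of codimension at least $p$. Then
$$K_W^{(p)}(Y)=\operatorname{fib}\big(K^{(p)}(Y)\to K^{(p)}(Y\setminus W)\big)$$
has homotopy only in degree $0$. Euler characteristics at generic points identify $\pi_0$ with the codimension $p$ rational cycles supported on $W$.

Indeed, by purity the coniveau spectral sequence has terms $K_i(k(y))^{(p-c)}$, where $y\in W$ has codimension $c\ge p$ [So, Thm. 4; CD, 14.4.1]. These vanish unless $c=p$ and $i=0$. The identification commutes with pull-backs that preserve the codimension bound [GS1].

### 3.2. A realization functor

Let $\mathcal S$ be the category of open subschemes of affine spaces over $X$, with $X$-morphisms. For a presheaf $G$ of spaces or spectra on $\mathcal S$, put
$$\Lambda G=\Big|\,n\mapsto\varinjlim_{N,W}G\big((X\times\mathbb A^N\times\Delta^n)\setminus W\big)\Big|,$$
where $W$ runs over the $\mathcal C$-admissible closed sets.

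The functor $\Lambda$ preserves homotopy colimits and finite products. It commutes with $\Omega^\infty$ on connective spectra. The coordinate of $\Delta^1$ joins $0$ to $1$ in $\Lambda\mathbb A^1$, so $\Lambda$ takes $\mathbb A^1$-homotopies to homotopies.

By (K1) and (K2), there is a fibre sequence, natural in $\mathcal C$,
$$S^p_{\mathcal C}(X)_{\mathbb Q}\longrightarrow K^{(p)}(X)\longrightarrow\Lambda K^{(p)}.\tag{3.1}$$
By Lemma 2.2, Theorem B follows once we show that $\Lambda K^{(p)}=0$.

Let $\mathrm{Vect}$ be the presheaf of groupoids of vector bundles, and put $M=\Lambda\mathrm{Vect}$. The natural map $\Sigma^\infty_+M\to\Lambda K$ induces
$$\varepsilon:H_j(M;\mathbb Q)\to\pi_j\Lambda K_{\mathbb Q}\to\pi_j\Lambda K^{(p)}.$$
We show that $\varepsilon$ is both surjective and zero.

**Lemma 3.1.** *The map $\varepsilon$ is surjective.*

*Proof.* Let $\mathrm{Fl}_k$ be the presheaf of groupoids of flags of subbundles $E_1\subset\dots\subset E_k$. This is the $k$-th term of Waldhausen's construction. The associated graded map $\mathrm{Fl}_k\to\mathrm{Vect}^k$ has the split flag as a section. The Rees flag, whose $j$-th term is
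$$\sum_{i\le j}t^iE_i[t]\subset E_j[t],$$
is the given flag at $t=1$ and the split flag at $t=0$. Thus $\Lambda\mathrm{Fl}_k\simeq M^k$.

So $\Lambda\mathrm{Fl}_\bullet$ is the bar construction of $M$ under direct sum. Its realization is $\Lambda\Omega^\infty\Sigma K=\Omega^\infty\Sigma\Lambda K$. Since $M$ is homotopy commutative, the group completion theorem [MS] gives
$$H_*(\Omega^\infty\Lambda K;\mathbb Q)=H_*(M;\mathbb Q)[\pi_0(M)^{-1}].$$

The natural map $H_j(\Omega^\infty\Lambda K;\mathbb Q)\to\pi_j\Lambda K_{\mathbb Q}$ is surjective, since it retracts the Hurewicz map. For $j>0$ it is invariant under translation by $\pi_0$. It is therefore already surjective on $H_j(M;\mathbb Q)$. For $j=0$, use that $\pi_0M$ generates $\pi_0\Lambda K$. Finally, $K^{(p)}$ is a retract of $K_{\mathbb Q}$. ∎

Let $\mathrm{Gr}_e$ be the $X$-scheme of locally free quotients of $\mathcal O^e$, of all ranks, with universal quotient $\mathcal Q$.

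**Lemma 3.2.** *Every class in $H_j(M;\mathbb Q)$ comes, for some $e$ and $m$, from $\Lambda\mathrm{Gr}_e$ through the map classifying $\mathcal Q\otimes L^{-m}$.*

*Proof.* The bundle $L$ is ample on each object of $\mathcal S$. So $\mathrm{Vect}$ is the increasing union of the subpresheaves $\mathrm{Vect}_m$ of bundles $E$ with $E\otimes L^m$ globally generated. It suffices to show that $\Lambda$ takes
$$\varinjlim_e\mathrm{Gr}_e\to\mathrm{Vect}_m$$
to a homology equivalence.

The target is a homotopy colimit of representable presheaves. Such colimits commute with base change and with $\Lambda$. We may therefore base change along a map $U\to\mathrm{Vect}_m$ with $U\in\mathcal S$, given by a bundle $E$. The source becomes $\varinjlim_eI_e$, where $I_e$ is the presheaf over $U$ of surjections $\sigma:\mathcal O^e\to E\otimes L^m$.

Fix a surjection $\sigma_0:\mathcal O_U^{e_0}\to E\otimes L^m$. The homotopies $(\sigma,t\sigma_0)$ and $(t\sigma,\sigma_0)$ join the transition map $I_e\to I_{e+e_0}$, $\sigma\mapsto(\sigma,0)$, to the map $\sigma\mapsto(0,\sigma_0)$. The latter factors through a section $U\to I_{e+e_0}$. Hence $\varinjlim_eH_*(\Lambda I_e)\cong H_*(\Lambda U)$. ∎

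**Lemma 3.3.** *Let $Y$ be a component of $\mathrm{Gr}_e$. There are an integer $k$ and a closed set $\Sigma\subset Y\times\mathbb A^k$, of codimension at least $p$ in every fibre over $Y$, such that $\mathrm{ch}_p(\mathcal Q\otimes L^{-m})$ vanishes on $Y'=(Y\times\mathbb A^k)\setminus\Sigma$. Moreover, $\Lambda Y'\to\Lambda Y$ is surjective on homology.*

*Proof.* The class is a linear combination of monomials $c_{i_1}(E_1)\cdots c_{i_l}(E_l)$. Here $\sum i_\nu=p$, $i_\nu\le\operatorname{rk}E_\nu$, and each $E_\nu\in\{\mathcal Q,L\}$ is globally generated.

For each factor $c_i(E)$, form $\operatorname{rk}E-i+1$ linear combinations of generating sections of $E$, using new parameters as coefficients. In every fibre over $Y$, the locus where these are dependent has codimension $i$. Outside that locus $c_i(E)=0$, so $c_i(E)$ lifts to $K_0$ with supports in it.

The monomial is therefore supported on the intersection of the loci of its factors. This intersection has fibrewise codimension $p$, because different factors use different parameters. Let $\Sigma$ be the union over all monomials.

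For the last claim, fix $N$ and let $\sigma:(X\times\mathbb A^N\times\Delta^n)\setminus W\to Y$ be a simplex. The set
$$W'=(W\times\mathbb A^k)\cup(\sigma\times\mathrm{id})^{-1}(\Sigma)$$
is closed in $X\times\mathbb A^{N+k}\times\Delta^n$. It is $\mathcal C$-admissible, because the fibrewise bound on the second part survives every base change.

Restricting $\sigma\times\mathrm{id}$ to the complement of $W'$ gives a simplex of $Y'$ with $N+k$ parameters. This construction is simplicial. Its composite with the projection to $Y$ is the transition map from $N$ to $N+k$ parameters. Every homology class of $\Lambda Y$ occurs at some finite $N$, so it lifts. ∎

*Proof of Theorem B.* By Lemmas 3.2 and 3.3, $H_j(M;\mathbb Q)$ is spanned by images of groups $H_j(\Lambda Y';\mathbb Q)$. For each such $Y'$, the composite $Y'\to\mathrm{Vect}\to\Omega^\infty K^{(p)}$ is null-homotopic, since it classifies $0\in K_0(Y')^{(p)}$. Thus $\varepsilon=0$.

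Lemma 3.1 now gives $\Lambda K^{(p)}=0$. Apply (3.1) and Lemma 2.2 to $\mathcal C$ and to $\{\mathrm{id}_X\}$. ∎

## 4. Localization

We use cubical subdivision and monomial maps, as in [Bl] and [L2]. We control closures by Gröbner degenerations, a device familiar from tropical geometry. This gives estimates at *all* values of the subdivision point, so that Lemma 2.1 applies.

### 4.1. Gröbner degenerations

For $w\in\mathbb N^n$, let $\mathrm{in}_wf$ be the sum of the terms of a polynomial $f$ of least $w$-weight. For an ideal $I$, let $\mathrm{in}_wI$ be the ideal generated by all $\mathrm{in}_wf$ with $f\in I$.

The next lemma is the existence of universal Gröbner bases. We give the compactness proof, in the style of Schwartz and Sikora, because we need it over a ring.

**Lemma 4.1.** *Let $R$ be Noetherian and $I\subset R[t_1,\dots,t_n]$ an ideal. There is a finite set $G\subset I$ such that $\{\mathrm{in}_wg:g\in G\}$ generates $\mathrm{in}_wI$ for every $w$.*

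*Proof.* Let $J\subset R[t_0,\dots,t_n]$ be the homogenization of $I$. The translation-invariant total orders on $\mathbb Z^{n+1}$ form a compact space in the product topology. For such an order $\prec$, let $J_\prec$ be the ideal generated by the least terms, with their coefficients, of homogeneous elements of $J$. Choose a finite homogeneous set $G_\prec\subset J$ whose least terms generate $J_\prec$.

Let $\prec'$ be an order that selects the same least terms in $G_\prec$. This is an open condition. Given a homogeneous $f\in J$, run through the finitely many monomials of its degree in increasing $\prec'$-order. Whenever the current term lies in $J_\prec$, cancel it using multiples of elements of $G_\prec$. Apart from that term, only later terms change.

The remainder lies in $J$ and has no non-zero term in $J_\prec$, so it is zero. Thus
$$f=\sum_la_lt^{\gamma_l}g_l,\qquad a_l\in R,\quad g_l\in G_\prec,$$
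where no $t^{\gamma_l}g_l$ contains a monomial $\prec'$-smaller than the least monomial of $f$. If $\prec'$ refines the weight $(0,w)$, it follows that $\mathrm{in}_{(0,w)}f$ lies in the ideal of the $\mathrm{in}_{(0,w)}g_l$.

By compactness, finitely many sets $G_\prec$ serve all orders $\prec'$. Take their union and set $t_0=1$. ∎

For a tuple $\rho=(\rho_1,\dots,\rho_k)$ of vectors in $\mathbb N^n\setminus\{0\}$, define
$$m_\rho:\square^k\to\mathbb A^n,\qquad m_\rho(s)_i=\prod_js_j^{\rho_{j,i}}.$$
Products of vectors are taken coordinatewise. Call $\rho$ *small* for a set of linear hyperplanes if none of them strictly separates two of the $\rho_j$.

**Lemma 4.2.** *Let $V\subset X\times\mathbb A^n$ be integral and closed. Let $V_\rho\subset X\times\mathbb A^n\times\square^k$ be the closure of*
$$\{(x,u,s):s\in\mathbb G_m^k,\ (x,u\,m_\rho(s))\in V\}.$$
*There is a finite set of rational hyperplanes such that, for every small $\rho$ and every face $\Gamma$ of $\square^k$,*
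$$\dim\big(V_\rho\cap(X\times\mathbb A^n\times\Gamma)\big)\le\dim V+\dim\Gamma.$$

*Proof.* Using a finite affine cover, assume $X=\operatorname{Spec}R$. Let $I$ be the ideal of $V$.

First take one vector $w\in\mathbb N^n$, and define $V_{(w)}$ in the same way. It is integral of dimension $\dim V+1$, so its fibre at $s=0$ has dimension at most $\dim V$. Its ideal is spanned by those expressions $s^af(us^w)$, with $f\in I$ and $a\in\mathbb Z$, that are polynomial in $s$. At $s=0$ these become $\mathrm{in}_wf$ or $0$. Hence
$$\dim V(\mathrm{in}_wI)\le\dim V.\tag{4.1}$$

Take $G$ as in Lemma 4.1. Use the hyperplanes $(\alpha-\beta)^\perp$, where $\alpha\ne\beta$ are exponents occurring in the same element of $G$.

Let $\rho$ be small and let $g=\sum a_\beta t^\beta\in G$. Choose an exponent $\alpha$ of $g$ minimizing $\sum_j\langle\rho_j,\alpha\rangle$. For any exponent $\beta$ of $g$, the numbers $\langle\rho_j,\beta-\alpha\rangle$ have non-negative sum, and no two have opposite signs. So they are all non-negative. Therefore
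$$\tilde g=\sum_\beta a_\beta u^\beta\prod_js_j^{\langle\rho_j,\beta-\alpha\rangle}$$
is a polynomial, and it vanishes on $V_\rho$.

On an open face $\Gamma^\circ$, we have $s_j=0$ for $j$ in some set $B$, and the other $s_j$ are units. Put $w=\sum_{j\in B}\rho_j$, and let $m'(s)$ be the monomial vector formed from the remaining variables. On this face, $\tilde g$ is a unit times $(\mathrm{in}_wg)(u\,m'(s))$.

After the automorphism $u\mapsto u\,m'(s)$, the part of $V_\rho$ over $\Gamma^\circ$ thus lies in $V(\mathrm{in}_wI)\times\Gamma^\circ$. Apply (4.1). ∎

### 4.2. Proof of Theorem C

Put $U=X\setminus Y$, and let $Q(X)$ be the cubical group $Z_r(U,\bullet)/\operatorname{im}Z_r(X,\bullet)$. The kernel of restriction is $Z_r(Y,\bullet)$. So we must show that the normalized complex of $Q(X)$ is acyclic.

Taking closures shows that $Q(X)_0=0$. Let $n\ge1$. By (F2), a class in degree $n$ is represented by a chain $W\in Z_r(U,n)$ all of whose faces vanish in $Q(X)$. By Lemma 2.1, it suffices to show that $W$ becomes a boundary in $Q(X\times\mathbb A^n)$. Let $c_1,\dots,c_n$ be the parameters.

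Call a polynomial map $\varphi:\mathbb A^N\times\square^k\to\square^n$ over $\mathbb Z$ *good* if it maps each $\mathbb A^N\times\Gamma^\circ$ flatly into some face of $\square^n$. Pull-back by a good map preserves admissibility over both $U$ and $X$, so it acts on $Q$. If a good map factors through a proper face, then $\varphi^*W=0$ in $Q$, by (F1).

**Step 1: subdivision.** Put
$$b_iW=W(\dots,c_iy_i,\dots)-W(\dots,1+(c_i-1)y_i,\dots),$$
where the notation denotes pull-back. All faces of $b_iW$ vanish in $Q$, since the two terms cancel at $y_i=1$. Consider
$$T=W\big(y_1,\dots,y_{i-1},\ y_i(1+(c_i-1)y_{i+1}),\ y_{i+2},\dots,y_{n+1}\big).$$
These substitutions are good. For the last one, the map is smooth in $c_i$ where $y_iy_{i+1}\ne0$. Elsewhere its $i$-th coordinate is $0$ or $y_i$.

Computing faces gives $\partial T=(-1)^i(W-b_iW)$ in $Q$. Repeating this, with earlier parameters absorbed into $X$, shows that $W$ is homologous to $b_n\cdots b_1W$.

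**Step 2: monomial subdivision.** For a tuple $\rho$ of length $k$ and a vertex $v\in\{0,1\}^n$, put
$$\varphi_{v,\rho}(c,s)=v+(c-v)\,m_\rho(s),\qquad\Phi(\rho)=\sum_v(-1)^{|v|}\varphi_{v,\rho}^*W\in Q(X\times\mathbb A^n)_k.$$
On an open face, each coordinate of $m_\rho$ is zero or a unit. So $\varphi_{v,\rho}$ is good. The following properties are immediate.

- $\Phi(e_1,\dots,e_n)=b_n\cdots b_1W$.
- $\partial_j^0\Phi(\rho)=0$, since $\rho_j\ne0$ forces the face $s_j=0$ into a proper face of $\square^n$.
- $\partial_j^1\Phi(\rho)=\Phi(\rho_1,\dots,\widehat{\rho_j},\dots,\rho_k)$.
- $\Phi(\rho)=0$ if, for some $i$, all $\rho_j$ have $i$-th coordinate zero, since the terms with $v_i=0$ and $v_i=1$ cancel.

Thus $\Phi$ is a chain map on the complex of ordered tuples in $\mathbb N^n\setminus\{0\}$, modulo tuples lying in a coordinate hyperplane.

For each vertex $v$ and each component of $W$, take the closure in $X\times\mathbb A^n$ and translate it by $-v$. Collect the hyperplanes given by Lemma 4.2 for these finitely many schemes $V$.

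Choose a rational triangulation of the simplex spanned by $e_1,\dots,e_n$, subordinate to these hyperplanes. Replace each vertex by the primitive lattice vector on its ray. The fundamental chain becomes a signed sum of small $n$-tuples.

For each face of the simplex, the augmented complex of tuples in the cone over that face is acyclic: prepending a fixed vector contracts it. By the acyclic carrier theorem, the fundamental chain is homologous to $(e_1,\dots,e_n)$, modulo tuples in coordinate hyperplanes. Hence $W$ is homologous to a signed sum of chains $\Phi(\rho)$ with $\rho$ small.

**Step 3: small tuples give zero.** Let $\rho$ be small. The chain $\varphi_{v,\rho}^*W$ is admissible over $U\times\mathbb A^n$, so none of its components lies in a face $s_j=0$. In the coordinates $u=c-v$, the closure of each component therefore lies in one of the schemes $V_\rho$, where $\dim V=r+n$.

By Lemma 4.2, these closures are admissible over $X\times\mathbb A^n$. So $\Phi(\rho)=0$ in $Q(X\times\mathbb A^n)$, and $W$ is a boundary there. ∎

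## 5. Proof of Theorem A

### 5.1. Analytic input

Chains $Z\in z^p(X)_n$ and $W\in z^q(X)_m$ *meet properly* if their pull-backs to $X\times\square^{n+m}$ intersect in codimension at least $p+q$ on every face.

We use the following results of [BG]. They concern only the smooth projective generic fibres. Green currents are taken modulo $\operatorname{im}d$.

**(G1)** The inclusion $\mathfrak D\subset{}'\mathfrak D$ is a quasi-isomorphism. The chain map $\mathcal P$ commutes with proper push-forward, and smooth proper push-forward preserves Green currents [BG, §4, 5.2, 5.5, 6.16]. By its definition, $\mathcal P$ is alternating in the cube coordinates.

**(G2)** If cycles $Z,W$ of degrees $n,m$ meet properly, there is a bilinear product $g_Z*g_W$. It is a Green current for $Z\cdot W$, with form $\omega(Z,g_Z)\,\omega(W,g_W)$. It is associative when the intersections involved are proper, it has unit $(X_F,0)$, and $g_Z*g_W=(-1)^{nm}g_W*g_Z$ [BG, 6.18–6.22].

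**(G3)** If a chain $T$ meets the cycle $W$ properly, then $(-\mathcal P(T))*g_W=-\mathcal P(T\cdot W)$. Here $-\mathcal P(T)$ is regarded as a Green current for $\partial T$ [BG, 7.13].

**(G4)** For cycles in good position, Green currents have functorial pull-backs. These respect $*$, satisfy the projection formula, and satisfy $f^*(-\mathcal P(T))=-\mathcal P(f^*T)$ [BG, 6.17, 6.23, 7.10].

**(G5)** For $h(y_1,\dots,y_{k+1})=(y_2,\dots,y_k,y_1y_{k+1})$, we have $\mathcal P(h^*V)=0$ for every normalized chain $V$ of degree $k$ [BG, proof of 7.14].

### 5.2. Exact sequences and moving arithmetic cycles

Fix $p$ and $n$, and put $a=2p-n$. Let $\overline{\mathfrak D}$ be the quotient of ${}'\mathfrak D(X,p)$ by the subcomplex of smooth forms of degree at least $a$. Define
$$E_k(X)=z^p(X)_k\oplus\overline{\mathfrak D}^{\,2p-k-1},\qquad d(Z,g)=(\partial Z,\,-\mathcal P(Z)-dg).$$
Directly from the definitions,
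$$H_nE(X)=\widehat{\mathrm{CH}}^p(X,n),\qquad H_{n+1}E(X)=\widehat{\mathrm{CH}}^p(X,n+1)^0.$$

By (G1), $H^{a-1}(\overline{\mathfrak D})=\mathfrak D^{a-1}/\operatorname{im}d$, and $H^j(\overline{\mathfrak D})=0$ for $j\ge a$. The long exact sequence of this cone, together with Theorem B, proves (1). It also gives $H_{n-1}E(X)=\mathrm{CH}^p(X,n-1)$.

In (5), $X$ and $U$ have the same generic fibre. So the kernel of $E(X)\to E(U)$ is the complex of chains supported over $Y$. The cokernel is acyclic by Theorem C. The homology sequence is (5).

Replacing $z^p(X)$ by $z^p_{\mathcal C}(X)$ in $E(X)$ does not change its rational homology, by Theorem B. With rational coefficients, which we use from now on, this says:

**(M)** *Every class in $\widehat{\mathrm{CH}}^p(X,n)_{\mathbb Q}$ has a $\mathcal C$-admissible representative. Two such representatives differ by $(\partial T,-\mathcal P(T))$ with $T$ also $\mathcal C$-admissible.*

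### 5.3. The product

For chains meeting properly, define $Z\cdot W$ by Serre's Tor formula on the regular scheme $X\times\square^{n+m}$. Define pull-backs in good position in the same way.

By [GS1], these are the operations on $K_0$ with supports, modulo higher codimension. So they are commutative, associative and functorial, and satisfy the projection formula, whenever all supports involved have the expected codimension. In particular they commute with faces, and
$$\partial(Z\cdot W)=\partial Z\cdot W+(-1)^nZ\cdot\partial W.$$

For $W\in z^q(X)_m$, let $\mathcal C(W)$ consist of $\mathrm{id}_X$ and the maps $|W|\cap(X\times\Gamma)\to X$, for all faces $\Gamma$ of $\square^m$. Each such set is empty or of pure codimension $q$ in the regular scheme $X\times\Gamma$. Hence $Z$ meets $W$ properly if and only if $Z$ is $\mathcal C(W)$-admissible.

By (M), representatives meeting properly exist. By (G2), $(Z\cdot W,g_Z*g_W)$ is then an arithmetic cycle.

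**Independence of representatives.** Fix $(W,g_W)$. By (M), two permitted choices of $(Z,g_Z)$ differ by $(\partial T,-\mathcal P(T))$, with $T$ meeting $W$ properly. By (G3), the products differ by $(\partial(T\cdot W),-\mathcal P(T\cdot W))$, which has class zero.

Now fix $(Z,g_Z)$. Two permitted choices of $(W,g_W)$ differ by $(\partial T,-\mathcal P(T))$, with $T$ of degree $m+1$ meeting $Z$ properly. By (G1)–(G3),
$$g_Z*(-\mathcal P(T))=-(-1)^{nm}\mathcal P(T\cdot Z)=-(-1)^n\mathcal P(Z\cdot T).$$
So the products differ by $(-1)^n(\partial(Z\cdot T),-\mathcal P(Z\cdot T))$, again of class zero.

To compare arbitrary permitted pairs $(Z,W)$ and $(Z',W')$, pass through a representative of the first class that is admissible for $\mathcal C(W)\cup\mathcal C(W')$. The same choice proves bilinearity.

The unit is $(X,0)$. Multiplicativity of $\zeta$, of $\omega$, and of restriction to $X_F$ follows from the formula.

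**Associativity.** Given three classes, choose a representative $V$ of the third. Choose a representative $W$ of the second that meets $V$ properly. By (M), choose a representative $Z$ of the first that is admissible for $\mathcal C(V)$, for $\mathcal C(W)$, and for the intersections of $|W|\times_X|V|$ with all faces. All intersections are now proper. Associativity holds for the cycles, and for the currents by (G2).

**Commutativity.** By (F2) and (M), we can choose $W$, and then $Z$ meeting it properly, with all faces zero. Then $V=Z\cdot W$ has all faces zero.

Put $k=n+m$. If $k=0$, commutativity follows from (G2). Otherwise let $\tau(y_1,\dots,y_k)=(y_2,\dots,y_k,y_1)$. The map $h$ of (G5) is defined over $\mathbb Z$ and maps each face flatly onto a face. So $h^*V$ is admissible over $X$, and
$$\partial h^*V=-V+(-1)^{k-1}\tau^*V,\qquad\mathcal P(h^*V)=0.$$
Iterate until the two blocks of coordinates have been exchanged. Since $m(k-1)\equiv nm\pmod2$, we obtain
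$$Z\cdot W-(-1)^{nm}W\cdot Z=\partial T,\qquad\mathcal P(T)=0.$$
Together with (G2), this proves graded commutativity and completes (2).

### 5.4. Functoriality

For $f:Y\to X$, apply (M) with $f\in\mathcal C$ and put $f^*(Z,g)=(f^*Z,f^*g)$. This is well defined by (M) and (G4). For a composite $f\circ f'$, include both $f$ and $f\circ f'$ in $\mathcal C$. Functoriality then holds on representatives.

For multiplicativity, first choose $W$ admissible for $f$. Then choose $Z$ admissible for $f$, for $\mathcal C(W)$, and for all maps $f^{-1}|W|\cap(Y\times\Gamma)\to X$. Then $f^*(Z\cdot W)=f^*Z\cdot f^*W$, and (G4) gives the identity for currents. This proves (3).

For (4), put $f_*(W,g)=(f_*W,f_*g)$. Proper push-forward preserves admissibility and commutes with faces. By (G1), this gives a functorial map with integer coefficients.

Given $(W,g_W)$ on $Y$, choose $Z$ on $X$ admissible for $f$, for $\mathcal C(f_*W)$, and for the composites of the members of $\mathcal C(W)$ with $f$. The projection formula then holds for the cycles, and for the currents by (G4). ∎

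## 6. Proof of Theorem D

Let $D(z)=\operatorname{Im}\mathrm{Li}_2(z)+\arg(1-z)\log|z|$ be the Bloch–Wigner function. By [BG, §8.2], after rescaling, $\widehat{\mathrm{CH}}^2(\mathbb Q(i),2)_{\mathbb Q}$ is the quotient of $\mathbb R$ by a one-dimensional $\mathbb Q$-subspace, and $\langle\alpha\rangle\cdot\langle1-\alpha\rangle$ is the class of $D(\alpha)$.

The field $\mathbb Q(i)$ has infinitely many points on the unit circle. So Theorem D follows from the next statement.

**Proposition 6.1.** *Let $a_1,\dots,a_m\in\mathbb Q(i)$ be distinct, with $|a_j|=1$ and $\operatorname{Im}a_j>0$. For all sufficiently large integers $N$, the numbers $D(a_j/N)$ span a $\mathbb Q$-vector space of dimension at least $m-1$.*

*Proof.* We use the following theorem of Galochkin, Bombieri and the Chudnovskys, in the form [CDT, Thm. 15.1.3]. If finitely many $G$-functions in $\mathbb Q[[x]]$ are linearly independent over $\mathbb Q(x)$, then their values at $1/N$ are linearly independent over $\mathbb Q$ for all large $N$.

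Consider the $G$-functions with rational coefficients
$$f_j(x)=\frac{\mathrm{Li}_2(a_jx)-\mathrm{Li}_2(\bar a_jx)}{2i},\qquad g_j(x)=\frac{\mathrm{Li}_1(a_jx)-\mathrm{Li}_1(\bar a_jx)}{2i}.$$
We claim that the $m^2$ products $f_jg_k$, which are again $G$-functions, are linearly independent over $\mathbb Q(x)$.

The $2m$ points $a_j^{\pm1}$ are distinct. Let $\gamma_j$ be a simple loop that starts near $0$ and encircles only $1/a_j$. Continuation along $\gamma_j$ adds a constant $\kappa\ne0$ to $g_j$, adds $\kappa\log(a_jx)$ to $f_j$, and fixes the other functions.

Suppose $\sum r_{jk}f_jg_k=0$ with $r_{jk}\in\mathbb Q(x)$, and continue along $\gamma_j$. Everything except the logarithm is meromorphic at $0$. So the coefficient of the logarithm vanishes:
$$\sum_kr_{jk}(g_k+\kappa\delta_{jk})=0.$$
Continuing this identity along $\gamma_k$ gives $r_{jk}=0$, which proves the claim.

Fix $N$ so large that the numbers $f_j(1/N)g_k(1/N)$ are linearly independent over $\mathbb Q$. Write $\mathbf f,\mathbf g\in\mathbb R^m$ for the vectors of values at $1/N$. Since $|a_j|=1$,
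$$D(a_j/N)=\mathbf f_j+\mathbf g_j\log N.$$
Suppose that $\lambda,\mu\in\mathbb Q^m$ are two linear relations among these numbers. Eliminating $\log N$ gives
$$0=(\lambda\cdot\mathbf f)(\mu\cdot\mathbf g)-(\mu\cdot\mathbf f)(\lambda\cdot\mathbf g)=\sum_{j,k}(\lambda_j\mu_k-\mu_j\lambda_k)\,\mathbf f_j\mathbf g_k.$$
Hence $\lambda$ and $\mu$ are linearly dependent. So the space of relations has dimension at most one. ∎

## References

- [BF] J. I. Burgos Gil, E. Feliu, *Higher arithmetic Chow groups*, Comment. Math. Helv. 87 (2012).
- [BG] J. I. Burgos Gil, S. Goswami, *Higher arithmetic intersection theory*, Adv. Math. 346 (2019). Numbering follows the preprint arXiv:1712.10150.
- [Bl] S. Bloch, *The moving lemma for higher Chow groups*, J. Algebraic Geom. 3 (1994).
- [BT] U. Bunke, G. Tamme, *Multiplicative differential algebraic K-theory and applications*, arXiv:1311.1421.
- [CD] D.-C. Cisinski, F. Déglise, *Triangulated categories of mixed motives*, Springer, 2019.
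- [CDT] F. Calegari, V. Dimitrov, Y. Tang, *The linear independence of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$*, arXiv:2408.15403.
- [Fu] W. Fulton, *Intersection theory*, 2nd ed., Springer, 1998.
- [Go] A. Goncharov, *Polylogarithms, regulators, and Arakelov motivic complexes*, J. Amer. Math. Soc. 18 (2005).
- [GS1] H. Gillet, C. Soulé, *Intersection theory using Adams operations*, Invent. Math. 90 (1987).
- [GS2] H. Gillet, C. Soulé, *Arithmetic intersection theory*, Publ. Math. IHÉS 72 (1990).
- [GW] D. Grayson, M. Walker, *Geometric models for algebraic K-theory*, K-Theory 20 (2000).
- [HS] A. Holmstrom, J. Scholbach, *Arakelov motivic cohomology I*, arXiv:1012.2523; J. Scholbach, *Arakelov motivic cohomology II*, arXiv:1205.3890.
- [L1] M. Levine, *Bloch's higher Chow groups revisited*, Astérisque 226 (1994).
- [L2] M. Levine, *Techniques of localization in the theory of algebraic cycles*, J. Algebraic Geom. 10 (2001).
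- [MS] D. McDuff, G. Segal, *Homology fibrations and the "group-completion" theorem*, Invent. Math. 31 (1976).
- [Ri] J. Riou, *Algebraic K-theory, $\mathbb A^1$-homotopy and Riemann–Roch theorems*, J. Topol. 3 (2010).
- [So] C. Soulé, *Opérations en K-théorie algébrique*, Canad. J. Math. 37 (1985).
- [Sp] M. Spitzweck, *A commutative $\mathbb P^1$-spectrum representing motivic cohomology over Dedekind domains*, arXiv:1207.4078.
- [St] *The Stacks project*, chapter "Chow Homology and Chern Classes".
- [Ta] Y. Takeda, *Higher arithmetic K-theory*, Publ. RIMS 41 (2005).
- [Xu] P. Xu, *A note on cubical Bloch–Levine cycle complexes*, arXiv:2607.01540.
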